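\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks, allcolors=blue]{hyperref}
\usepackage{fullpage}
\usepackage[linesnumbered,lined,boxed,noend]{algorithm2e}

\title{Improved Time Bounds for Subset Sum in Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\problem}[1]{\text{\textsf{#1}}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\sz}{\operatorname{sz}}
\newcommand{\Sample}{\textnormal{\textsc{Sample}}}
\newcommand{\Repair}{\textnormal{\textsc{Repair}}}
\newcommand{\Search}{\textnormal{\textsc{Search}}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{openproblem}{Open Problem}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]

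\begin{document}
\sloppy
\maketitle

\begin{abstract}
Almost ten years ago, Bansal, Garg, Nederlof, and Vyas (STOC 2017) showed that Subset Sum on $n$~integers can be solved in polynomial space and time $O^*(2^{0.86n})$. Chen, Jin, Williams, and Wu (SODA 2022) removed the random oracle from that algorithm, but, to our knowledge, the exponent has never been improved.

We give a polynomial-space algorithm with running time $O^*(2^{0.805n})$. It works on every input and needs no random oracle. The same bound follows for Knapsack.

The earlier algorithm is slowed down by subsets with equal sums. We show that these coincidences can be used: each of them yields a solution of a relaxed problem that lies close to a real solution. As in the filtering scheme of Belova, Chukhin, Kulikov, and Mihajlin (ESA 2024), we replace the input by exponentially many instances, one for each value of a short hint. We then bound the true and the false positives among their solutions separately.
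\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Overview}
An instance of \problem{Subset Sum} consists of integers $w_1,\dots,w_n$ and~$t$. A \emph{solution} is a vector $x\in\{0,1\}^n$ with $\sum_i w_ix_i=t$. We assume that the integers have $n^{O(1)}$ bits, and we write $O^*(\cdot)$ to suppress polynomial factors. Exhaustive search takes time $O^*(2^n)$ and polynomial space. This paper asks how much time can be saved if the space has to stay polynomial.

\subsection{Known Results}

\subsubsection{Time Complexity}
The meet-in-the-middle algorithm of Horowitz and Sahni~\cite{HS74} takes time $O^*(2^{n/2})$ and stores two lists of length $2^{n/2}$. For random instances, the representation technique of Howgrave-Graham and Joux~\cite{HJ10} is faster. In the worst case, the exponent $1/2$ was beaten only in 2026, by Li and Ye~\cite{LY26} and by a preprint of OpenAI~\cite{Ope26a} that gives time $O(2^{0.49n})$.

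\subsubsection{Space Complexity}
At running time $O^*(2^{n/2})$, the space was reduced to $O^*(2^{n/4})$ by Schroeppel and Shamir~\cite{SS81}, to $O^*(2^{0.249999n})$ by Nederlof and W\k{e}grzycki~\cite{NW21}, and to $O^*(2^{0.246n})$ by Belova, Chukhin, Kulikov, and Mihajlin~\cite{BCKM24}. A recent preprint~\cite{Ope26b} gives $O(2^{n/5})$ words. With less memory one can use dissection~\cite{DDKS12}, which works in the worst case as well~\cite{AKKM13}. Its time exponent tends to~$1$ as the space exponent tends to~$0$.

\subsubsection{Polynomial Space}
Two methods beat exhaustive search in polynomial space. The first is algebraic. If the input has only $D$ distinct subset sums, then hashing and a Fourier transform give time $O^*(D)$~\cite{LN10,KKN12}. The second is cycle finding, which Beame, Clifford, and Machmouchi~\cite{BCM13} analyzed for Element Distinctness. It gives time $O^*(2^{0.75n})$ when the two halves of the input have distinct subset sums, and it slows down as the sums start to repeat. For random instances, Becker, Coron, and Joux~\cite{BCJ11} obtained the heuristic bound $2^{0.72n}$.

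The work closest to ours is that of Bansal, Garg, Nederlof, and Vyas~\cite{BGNV18}. They proved that, on every input, one of the two methods runs in time $O^*(2^{0.86n})$. Their algorithm reads an exponentially long random string. Chen, Jin, Williams, and Wu~\cite{CJWW22} obtained the same bound without this assumption, and Lyu and Zhu~\cite{LZ23} simplified and extended that analysis. We know of no later improvement of the exponent.

\subsection{New Results}

\subsubsection{Improved Time Upper Bound in Polynomial Space}

\begin{restatable}{theorem}{maintheorem}\label{thm:main}
There is a Monte Carlo algorithm that solves \problem{Subset Sum} in time $O^*(2^{0.805n})$ and polynomial space. It always rejects a no-instance, and on a yes-instance it finds a solution with probability at least~$2/3$.
\end{restatable}

Nederlof, van Leeuwen, and van der Zwaan~\cite{NLZ12} reduce \problem{Knapsack} on $n$~items, in polynomial time, to the disjunction of polynomially many instances of \problem{Subset Sum} on $n$~integers. This gives the following.

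\begin{corollary}
There is a Monte Carlo algorithm that solves \problem{Knapsack} on $n$~items, with numbers of polynomial bit length, in time $O^*(2^{0.805n})$ and polynomial space.
\end{corollary}

Call $z\in\{-1,0,1\}^n$ a \emph{relation} if $\sum_i w_iz_i=0$. Two subsets have the same sum exactly when their difference is a relation, so relations are what slows down cycle finding. In~\cite{BGNV18}, they serve only to show that $D$ is small. This takes a very large number of relations, and the hardest inputs for that algorithm are those with a moderate number.

Our approach resembles the filtering scheme of Belova et al.~\cite{BCKM24}. They replace one instance by exponentially many, indexed by a hint: the remainder of a partial sum modulo a random prime. The candidates that pass the filter are divided into true and false positives, the latter are bounded in expectation, and a run is cut off when it becomes too long. If the excess comes from sums that are exactly equal, they do not treat it as a failure but extract information from it. They apply this at running time $O^*(2^{n/2})$ and do not study polynomial space.

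Our algorithm has two cases. When $D$ is small, the filter is a random prime. When $D$ is large, our hint is a sparse vector instead of a remainder, and it is chosen so that equal sums produce true positives. Let $x^*$ be a solution and let $z$ be a relation. The vector $x^*+z$ has the right sum and is close to~$x^*$. It may have entries $-1$ and~$2$, but after replacing $z$ by $-z$ if necessary, they occupy at most half of the support of~$z$. The hint~$e$ guesses these entries. We sample solutions $y\in\{0,1\}^n$ for the shifted target $t-\sum_i w_ie_i$, and search for a real solution near $y+e$. Entries outside $\{0,1\}$ were used in~\cite{BCJ11} to create more representations of one solution. Here the vectors $x^*+z$ are different solutions of a relaxed problem, and they come from the structure of the input.

A toy calculation shows the gain. Suppose that all nonzero relations have $s$~nonzero entries, that there are $K\ge 4^s$ of them, and that the search near $y+e$ is free. Cycle finding then takes time about $T=2^{0.75n}\sqrt{K4^{-s}}$. The hint costs a factor of about $\binom{n}{s/2}$, but any one of about $K$ vectors is now good enough. So we may choose between $T$ and $T\binom{n}{s/2}/K$. The smaller of the two is at most their geometric mean,
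\[
2^{0.75n}\sqrt{\tbinom{n}{s/2}4^{-s}}\le 2^{0.75n}(17/16)^{n/2}<2^{0.794n},
\]
whatever the value of~$K$.

In reality the search near $y+e$ is not free, and it is wasted on \emph{false positives}, the relaxed solutions that are far from~$x^*$. We show that they are rare when $D$ is large, and we do the search itself by a second round of cycle finding. Paying for this raises the exponent to $0.805$. Thus we do not reach the bound that holds for inputs without relations.

\begin{openproblem}
Can \problem{Subset Sum} be solved in time $O^*(2^{0.75n})$ and polynomial space on every input?
\end{openproblem}

\subsubsection{Sampling Collisions in Polynomial Space}
Cycle finding is usually asked to find one collision, so a lower bound on the probability of finding it suffices. We also need an upper bound, since otherwise the algorithm could return the same false positives again and again. For an array $a\colon[N]\to\mathbb Z$, a \emph{collision} is an ordered pair $(u,v)$ with $u\ne v$ and $a(u)=a(v)$. Let $\col(a)$ be the number of all pairs $(u,v)$ with $a(u)=a(v)$, including those with $u=v$. An array is \emph{explicit} if it has a description of size $n^{O(1)}$ from which each entry can be computed in time $n^{O(1)}$.

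\begin{restatable}{theorem}{samplertheorem}\label{thm:sampler}
Let $a$ be an explicit array whose length $N\le 2^n$ is a power of two, and let $1\le F\le N^2$. There is a randomized procedure $\Sample(a,F)$ that runs in time $O^*(N/\sqrt F)$ and polynomial space and returns at most one collision. Every collision is returned with probability at most $1/F$. If $\col(a)\le F$, then every collision is returned with probability $\Omega^*(1/F)$.
\end{restatable}

The hash functions behind this theorem, the lower bound on the probability, and the method of proof are due to~\cite{CJWW22,LZ23}. The use of two merging walks goes back to van Oorschot and Wiener~\cite{OW99}. Since we need the two-sided statement, we give a full proof in Section~\ref{sec:sampler}.

\section{General Setting}

\subsection{Prime Numbers}\label{sec:primes}
A uniformly random prime $p\in[P,2P]$ can be generated in expected time $\log^{O(1)}P$. This interval contains $\Omega(P/\log P)$ primes, and a nonzero integer~$m$ has at most $\log|m|$ prime divisors. Hence $p$ divides~$m$ with probability $O(\log|m|\cdot\log P/P)$. All logarithms are binary.

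\subsection{Probability Amplification}\label{sec:amplification}
Our algorithms output a vector only after checking that it is a solution. So they never err on a no-instance, and a run with wrong parameters costs nothing but time. If a run finds a solution within time~$T$ with probability $\Omega^*(1)$, then polynomially many runs, each cut off after time~$T$, find one with probability at least~$2/3$.

\subsection{Growth Rate}
We assume that $n$ is even and sufficiently large; if $n$ is odd, append a zero to the input. The notation $\Omega^*(\cdot)$ suppresses polynomial factors in the same way as $O^*(\cdot)$. For integers $m,j\ge0$ and any $\beta>0$, the binomial theorem gives
\begin{equation}\label{eq:binomial}
\binom mj\le(1+\beta)^m\beta^{-j}
\qquad\text{and}\qquad
\binom m{\lfloor m/2\rfloor}\ge\frac{2^m}{m+1}.
\end{equation}

\subsection{Sets and Sums}
For $x\in\mathbb Z^n$, let $w(x)=\sum_iw_ix_i$ and let $|x|$ be the number of nonzero entries of~$x$. A vector indexed by a subset of $[n]=\{1,\dots,n\}$ is extended by zeros. We measure the structure of the input by
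\[
D=\bigl|\{w(x)\colon x\in\{0,1\}^n\}\bigr|
\qquad\text{and}\qquad
W(\theta)=\sum_{z\text{ a relation}}\theta^{|z|}.
\]
The zero vector is a relation, so $W(\theta)\ge1$. Both quantities appear only in the analysis.

If an array~$a$ is the concatenation of $a'$ and~$a''$, then the inequality $(r+s)^2\le2r^2+2s^2$, applied to the multiplicities of each value, gives
\begin{equation}\label{eq:concat}
\col(a)\le2\col(a')+2\col(a'').
\end{equation}

\section{Algorithm for Instances with Few Sums}
When there are few distinct sums, a random prime removes all false positives. The following lemma is known~\cite{LN10,KKN12}, and we recall its short proof.

\begin{lemma}\label{lemma:few}
There is an algorithm that runs in time $O^*(2^{0.805n})$ and polynomial space and that finds a solution of every yes-instance with $D\le2^{0.805n}$ with probability at least~$1/2$.
\end{lemma}

\begin{proof}
Choose a random prime $p\in[P,2P]$, where $P=2^{0.805n}n^{C}$ for a large constant~$C$. There are at most $D$ nonzero numbers of the form $w(x)-t$. By Section~\ref{sec:primes}, with probability at least $2/3$ none of them is divisible by~$p$. In that case every $x\in\{0,1\}^n$ with $w(x)\equiv t\pmod p$ is a solution.

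Let $\zeta$ be a primitive complex $p$-th root of unity. For $I\subseteq[n]$ and $r\in\mathbb Z$, the number of $x\in\{0,1\}^I$ with $w(x)\equiv r\pmod p$ is
\[
\frac1p\sum_{j=0}^{p-1}\zeta^{-jr}\prod_{i\in I}\bigl(1+\zeta^{jw_i}\bigr).
\]
Each term can be computed with error below $1/4$ in polynomial time. So this number is found in time $O^*(p)$ and polynomial space. Fixing the coordinates one at a time while keeping the count positive, we obtain an~$x$ with $w(x)\equiv t\pmod p$.
\end{proof}

\section{Improved Time Upper Bound for Subset Sum}

\subsection{Algorithm}
Fix a yes-instance and a solution~$x^*$.

\begin{definition}
Let $\cY_k$ be the set of vectors $Y\in\{-1,0,1,2\}^n$ with $w(Y)=t$ that have exactly $k$ entries in $\{-1,2\}$. The coordinates of these entries are said to \emph{overflow}. Let $Y^\circ\in\{0,1\}^n$ be obtained from~$Y$ by replacing $-1$ with~$0$ and $2$ with~$1$. Given an integer~$b$, a vector $Y\in\cY_k$ is a \emph{true positive} if $x^*$ differs from $Y^\circ$ in exactly $b$ coordinates and none of them overflows. We write $\cG_{k,b}$ for the set of true positives.
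\end{definition}

The first lemma says that many relations give many true positives.

\begin{lemma}\label{lemma:true}
For every $\theta>0$, there are integers $0\le k\le b$ with $k+b\le n$ such that
\[
|\cG_{k,b}|\ge\frac{W(\theta)\,\theta^{-(k+b)}}{2(n+1)^2}.
\]
\end{lemma}

\begin{proof}
For a relation~$z$, let $k(z)$ be the number of overflowing coordinates of $x^*+z$, and let $b(z)=|z|-k(z)$. On an overflowing coordinate, $(x^*+z)^\circ$ agrees with~$x^*$. On every other coordinate of the support of~$z$, it differs from~$x^*$. Hence $x^*+z\in\cG_{k(z),b(z)}$.

Each coordinate of the support of~$z$ overflows in exactly one of $x^*+z$ and $x^*-z$, so $k(-z)=b(z)$. Therefore the relations with $k(z)\le b(z)$ contribute at least half of $W(\theta)$. The pair $(k(z),b(z))$ takes at most $(n+1)^2$ values, and we pick the one that contributes most.
\end{proof}

The second lemma bounds the number of all positives, true and false. It adapts to our larger alphabet the packing argument of~\cite{AKKN16,BGNV18}.

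\begin{lemma}\label{lemma:false}
For every $k$ and every $\gamma>0$, we have
$D\cdot|\cY_k|\le2^{1.5n}(1+\gamma)^n\gamma^{-k/2}$.
\end{lemma}

\begin{proof}
Let $\mathcal X\subseteq\{0,1\}^n$ contain one vector for each of the $D$ sums. The map $(x,Y)\mapsto x+Y$ is injective on $\mathcal X\times\cY_k$: the vector $x+Y$ determines $w(x)=w(x+Y)-t$, hence~$x$, and hence~$Y$. The complements $\bar x=(1,\dots,1)-x$ of the vectors of~$\mathcal X$ have distinct sums too, so $(x,Y)\mapsto\bar x+Y$ is also injective. Both maps take values in $\{-1,\dots,3\}^n$.

Put $\phi(1)=1$, $\phi(0)=\phi(2)=1/2$, and $\phi(-1)=\phi(3)=\gamma$. For a vector~$v$, let $\Phi(v)=\prod_i\phi(v_i)$. The sum of $\Phi$ over $\{-1,\dots,3\}^n$ is $(2+2\gamma)^n$. For every pair $(x,Y)$,
\[
\Phi(x+Y)\,\Phi(\bar x+Y)=\prod_i\phi(Y_i)\,\phi(Y_i+1)=2^{-n}\gamma^k .
\]
By the inequality of arithmetic and geometric means and by injectivity,
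\[
D\,|\cY_k|\,2^{-n/2}\gamma^{k/2}\le\sum_{x,Y}\frac{\Phi(x+Y)+\Phi(\bar x+Y)}2\le(2+2\gamma)^n .\qedhere
\]
\end{proof}

Next we describe how to sample from~$\cY_k$. Let $L\subseteq[n]$ have size $n/2$ and let $R=[n]\setminus L$. For a hint $e\in\{-1,0,1\}^n$, let $a_e$ be the array of length $N=2^{n/2+1}$ that lists
\[
w(y_L)\text{ for }y_L\in\{0,1\}^L,
\qquad\text{and then}\qquad
t-w(e)-w(y_R)\text{ for }y_R\in\{0,1\}^R .
\]
A collision between the two halves of~$a_e$ is the same as a vector $y=y_L+y_R\in\{0,1\}^n$ with $w(y+e)=t$.

\begin{lemma}\label{lemma:partition}
With probability at least $1/2$ over a uniformly random~$L$, all hints~$e$ satisfy
\[
\col(a_e)\le8(n+1)\,2^{0.543n}\,W(0.19).
\]
\end{lemma}

\begin{proof}
Let $c_L$ be the number of pairs $y,y'\in\{0,1\}^L$ with $w(y)=w(y')$, and define $c_R$ in the same way. By~\eqref{eq:concat}, $\col(a_e)\le2(c_L+c_R)$ for every~$e$. The difference of such a pair is a relation supported in~$L$, and each such relation~$z$ arises from $2^{n/2-|z|}$ pairs.

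Take each element of~$[n]$ independently with probability $0.38$ and condition on getting $n/2$ elements. The result is distributed as~$L$. By~\eqref{eq:binomial}, the condition has probability at least $(4\cdot0.38\cdot0.62)^{n/2}/(n+1)\ge2^{-0.043n}/(n+1)$. So $L$ contains the support of~$z$ with probability at most $(n+1)2^{0.043n}0.38^{|z|}$. Thus
\[
\mathbb E[c_R]=\mathbb E[c_L]\le(n+1)\,2^{0.543n}\,W(0.19),
\]
and Markov's inequality finishes the proof.
\end{proof}

It remains to get from a true positive to a solution. The procedure $\Repair(Y,b,F')$ does this as follows.
\begin{quote}
\begin{description}
\item[Stage 1: Splitting.] Put each of the $n-k$ coordinates that do not overflow into one of two sets $P$ and~$Q$, using independent fair coins. Stop if $|P|$ or $|Q|$ exceeds $(n-k)/2+1$.
\item[Stage 2: Defining the array.] For $S\subseteq[n]$, let $f_S$ be the vector that has entry $1-2Y^\circ_i$ for $i\in S$ and zeros elsewhere. Adding $f_S$ to $Y^\circ$ flips the coordinates in~$S$. The array~$a'$ lists $w(f_S)$ for all $S\subseteq P$ of size $\lfloor b/2\rfloor$, and then $t-w(Y^\circ)-w(f_{S})$ for all $S\subseteq Q$ of size $\lceil b/2\rceil$. Pad it with distinct unused integers up to the nearest power of two, denoted by~$N'$.
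\item[Stage 3: Searching.] Let $F''=\min\{F',N'^2\}$. Run $\Sample(a',F'')$ independently $O^*(F'')$ times. If it returns a collision between a set $S\subseteq P$ from the first part and a set $S'\subseteq Q$ from the second, output the solution $Y^\circ+f_S+f_{S'}$.
\end{description}
\end{quote}
The array~$a'$ is explicit, since the $j$-th subset of a given size can be computed in polynomial time.

\begin{lemma}\label{lemma:repair}
Let $0<\beta\le1/9$ and $\Lambda=(1+\beta)^{(n-k)/2}\beta^{-b/2}$. There is a power of two $F'\le4^n$, which does not depend on~$Y$, with the following properties. For every $Y\in\cY_k$, the procedure $\Repair(Y,b,F')$ runs in time
\[
T_{\mathrm{rep}}=O^*\bigl(\Lambda^{3/2}\,W(0.15)^{1/2}\bigr).
\]
For every $Y\in\cG_{k,b}$, it finds a solution with probability $\Omega^*(1)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:binomial}, $N'=O(\Lambda)$. Let $F'$ be a power of two of order $n^2\Lambda W(0.15)$, with a large enough constant factor. If it exceeds $4^n$, replace it by $4^n$; this does not change~$F''$. By Theorem~\ref{thm:sampler}, the running time is $O^*(N'\sqrt{F''})$, which is the claimed bound.

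Now let $Y\in\cG_{k,b}$. We first bound $\col(a')$. Suppose that $S,S'\subseteq P$ have size $b_1=\lfloor b/2\rfloor$ and $w(f_S)=w(f_{S'})$. Then $z=f_S-f_{S'}$ is a relation supported in~$P$, and it determines $S\setminus S'$ and $S'\setminus S$, both of size $|z|/2$. Given~$z$, the number of choices for $S\cap S'$ is at most
\[
\binom{|P|-|z|}{b_1-|z|/2}\le(1+\beta)^{|P|}\beta^{-b_1}\Bigl(\frac{\sqrt\beta}{1+\beta}\Bigr)^{|z|}=O(\Lambda)\cdot0.3^{|z|}.
\]
The last step uses $\beta\le1/9$. The same bound holds for~$Q$. Let $V$ be the sum of $0.3^{|z|}$ over the relations supported in~$P$, plus the same sum for~$Q$. By~\eqref{eq:concat}, and since the padding adds at most $N'$, we get $\col(a')=O(\Lambda V)$.

The support of~$z$ lies in~$P$ with probability at most $2^{-|z|}$, and likewise for~$Q$. So $\mathbb E[V]\le2W(0.15)$, and $V$ exceeds $4(n+1)^2W(0.15)$ with probability at most $\frac12(n+1)^{-2}$.

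Consider the event that $P$ receives exactly $\lfloor b/2\rfloor$ of the $b$ coordinates where $x^*$ and $Y^\circ$ differ, and exactly $\lfloor(n-k-b)/2\rfloor$ of the other coordinates. By~\eqref{eq:binomial}, it has probability at least $(n+1)^{-2}$. So with probability at least $\frac12(n+1)^{-2}$ it occurs together with the bound on~$V$. Then Stage~1 does not stop, $\col(a')\le F''$, and $x^*$ corresponds to a collision between the two parts of~$a'$. Each call to \Sample{} returns this collision with probability $\Omega^*(1/F'')$, so Stage~3 succeeds with constant probability.
\end{proof}

These steps are combined in Algorithm~\ref{alg:search}. The complete algorithm first runs the algorithm of Lemma~\ref{lemma:few}. It then runs $\Search(k,b,F,F')$ for all $0\le k\le b$ with $k+b\le n$ and all powers of two $F\le N^2$ and $F'\le4^n$. Each of these polynomially many runs is cut off after time $2^{0.805n}n^{O(1)}$.

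\begin{algorithm}[ht]
\DontPrintSemicolon
\SetKwInOut{Input}{Input}
\SetKwInOut{Output}{Output}
\Input{An instance $(w,t)$ and parameters $k,b,F,F'$.}
\Output{A solution, if one is found before the cutoff.}
Choose a uniformly random $L\subseteq[n]$ of size $n/2$\;
\While{the time limit is not reached}{
  Choose a uniformly random hint $e\in\{-1,0,1\}^n$ with $|e|=2k$\;
  \If{$\Sample(a_e,F)$ returns a collision between the two halves of $a_e$}{
    Let $y_L,y_R$ be the corresponding vectors and let $Y=y_L+y_R+e$\;
    \If{$Y\in\cY_k$}{
      \lIf{$k=0$}{\Return $Y$}
      \lIf{$\Repair(Y,b,F')$ finds a solution}{\Return it}
    }
  }
}
\caption{The procedure $\Search(k,b,F,F')$.}
\label{alg:search}
\end{algorithm}

\subsection{Correctness}
We say that an iteration of the loop \emph{produces} the vector~$Y$ that it computes. Let
\[
\pi_k=\frac{\binom{2k}k}{4^k\binom nk}=\Omega^*\Bigl(\tbinom nk^{-1}\Bigr).
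\]

\begin{lemma}\label{lemma:iteration}
Fix~$L$ and suppose that $\col(a_e)\le F$ for all~$e$. For every $Y\in\cY_k$, the probability that an iteration produces~$Y$ is at least $\Omega^*(\pi_k/F)$ and at most $2\pi_k/F$.
\end{lemma}

\begin{proof}
We count the hints with $Y-e\in\{0,1\}^n$. The support of such a hint consists of the $k$ overflowing coordinates and any $k$ others, and all its signs are forced by~$Y$. So the fraction of these hints is
\[
\frac{\binom{n-k}k}{\binom n{2k}4^k}=\pi_k .
\]
Other hints cannot produce~$Y$. Given one of these hints, the two halves of $Y-e$ index equal entries of~$a_e$, because $w(Y)=t$. The iteration produces~$Y$ exactly when \Sample{} returns these two indices, in either order. Now apply Theorem~\ref{thm:sampler}.
\end{proof}

\begin{lemma}\label{lemma:success}
Suppose that $\cG_{k,b}$ is not empty, that $L$ and~$F$ are as in Lemma~\ref{lemma:iteration}, and that $F'$ is as in Lemma~\ref{lemma:repair}. With probability at least $1/2$, \Search{} finds a solution within time $O^*(T_1+T_2)$, where
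\[
T_1=\frac{N\sqrt F\,\binom nk}{|\cG_{k,b}|}
\qquad\text{and}\qquad
T_2=\frac{|\cY_k|}{|\cG_{k,b}|}\cdot T_{\mathrm{rep}} .
\]
If $k=0$, the term $T_2$ can be omitted.
\end{lemma}

\begin{proof}
An iteration produces at most one vector. By Lemmas~\ref{lemma:iteration} and~\ref{lemma:repair}, it therefore finds a solution with probability $\Omega^*(|\cG_{k,b}|\pi_k/F)$. The iterations are independent, so with probability at least $3/4$ one of the first $M=O^*(F/(\pi_k|\cG_{k,b}|))$ iterations succeeds. Their calls to \Sample{} take time $O^*(MN/\sqrt F)=O^*(T_1)$.

By the upper bound in Lemma~\ref{lemma:iteration}, the expected number of calls to \Repair{} in these iterations is at most $2M\pi_k|\cY_k|/F=O^*(|\cY_k|/|\cG_{k,b}|)$. With probability at least $3/4$, the actual number is at most four times this bound. For $k=0$ there are no such calls.
\end{proof}

\subsection{Setting the Parameters}\label{sec:parameters}
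The algorithm tries all values of $k,b,F,F'$, so it is enough to exhibit one good choice. Define the \emph{excess} of the instance by
\[
\delta=\max\Bigl\{0,\ \tfrac1n\log W(0.15)-0.033,\ \tfrac1n\log W(0.19)-0.067\Bigr\}.
\]
Thus
\begin{equation}\label{eq:excess}
W(0.15)\le2^{(0.033+\delta)n}
\qquad\text{and}\qquad
W(0.19)\le2^{(0.067+\delta)n}.
\end{equation}
Let $F$ be the smallest power of two that is at least the bound of Lemma~\ref{lemma:partition}, or $N^2$ if that is smaller. With probability at least~$1/2$, the set~$L$ then satisfies the assumption of Lemma~\ref{lemma:iteration}. By~\eqref{eq:excess}, $F=O^*(2^{(0.61+\delta)n})$, and hence
\begin{equation}\label{eq:base}
N\sqrt F=O^*\bigl(2^{(0.805+\delta/2)n}\bigr).
\end{equation}

If $\delta=0$, take $k=b=0$. Then $\cG_{0,0}=\{x^*\}$, and Lemma~\ref{lemma:success} already gives time $O^*(2^{0.805n})$.

If $\delta>0$, one of the two inequalities in~\eqref{eq:excess} is an equality. Choose a row of the table
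\begin{center}
\begin{tabular}{cccc}
$\theta$&$\alpha$&$\beta$&$\gamma$\\\hline
$0.15$&$0.033$&$1/12$&$1/48$\\
$0.19$&$0.067$&$1/9$&$1/32$
\end{tabular}
\end{center}
for which $W(\theta)=2^{(\alpha+\delta)n}$. Take $k\le b$ from Lemma~\ref{lemma:true}, so that
\begin{equation}\label{eq:true}
|\cG_{k,b}|=\Omega^*\bigl(2^{(\alpha+\delta)n}\,\theta^{-(k+b)}\bigr).
\end{equation}
Finally, take $F'$ from Lemma~\ref{lemma:repair} for the value of~$\beta$ in this row.

\subsection{Time Complexity}
We now bound the two terms of Lemma~\ref{lemma:success} for $\delta>0$.

\begin{lemma}\label{lemma:t1}
If $\log(1+\theta^2)\le\alpha$, then $T_1=O^*(2^{0.805n})$.
\end{lemma}

\begin{proof}
By~\eqref{eq:binomial} and $k\le b$,
\[
\binom nk\le(1+\theta^2)^n\theta^{-2k}\le2^{\alpha n}\theta^{-(k+b)} .
\]
Together with~\eqref{eq:true}, this gives $\binom nk/|\cG_{k,b}|=O^*(2^{-\delta n})$. By~\eqref{eq:base}, $T_1=O^*(2^{(0.805-\delta/2)n})$.
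\end{proof}

\begin{lemma}\label{lemma:t2}
Let $D>2^{0.805n}$ and put
\[
\rho_1=\theta\,\gamma^{-1/2}(1+\beta)^{-3/4},\qquad
\rho_2=\theta\,\beta^{-3/4},\qquad
\eta=\log\bigl((1+\gamma)(1+\beta)^{3/4}\bigr).
\]
If $\rho_1,\rho_2\le1$, then $T_2=O^*(2^{(0.7115+\eta-\alpha)n})$.
\end{lemma}

\begin{proof}
Lemma~\ref{lemma:false} gives
\[
|\cY_k|\le2^{0.695n}(1+\gamma)^n\gamma^{-k/2}.
\]
Lemma~\ref{lemma:repair} and~\eqref{eq:excess} give
\[
T_{\mathrm{rep}}=O^*\bigl((1+\beta)^{3(n-k)/4}\,\beta^{-3b/4}\,2^{(0.0165+\delta/2)n}\bigr).
\]
Multiplying these bounds and dividing by~\eqref{eq:true}, we obtain
\[
T_2=O^*\bigl(2^{(0.7115+\eta-\alpha-\delta/2)n}\,\rho_1^k\,\rho_2^b\bigr).\qedhere
\]
\end{proof}

\subsection{Space Complexity}
The arrays $a_e$ and~$a'$ are never stored, since their entries are computed on demand. Apart from counters, the algorithm keeps the set~$L$, one hint, one vector~$Y$, the sets $P$ and~$Q$, and the memory of one call to \Sample{}. All of this has polynomial size, and so does the memory used in Lemma~\ref{lemma:few}.

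\subsection{Parameter Substitution}

\maintheorem*

\begin{proof}
Consider a yes-instance. If $D\le2^{0.805n}$, then Lemma~\ref{lemma:few} applies. The case $\delta=0$ was handled in Section~\ref{sec:parameters}. So let $D>2^{0.805n}$ and $\delta>0$. The two possible choices of the parameters give the following values, all rounded up.
\begin{center}
\begin{tabular}{cc|ccccc}
$\theta$&$\alpha$&$\log(1+\theta^2)$&$\rho_1$&$\rho_2$&$\eta$&$0.7115+\eta-\alpha$\\\hline
$0.15$&$0.033$&$0.0322$&$0.979$&$0.968$&$0.117$&$0.7955$\\
$0.19$&$0.067$&$0.0512$&$0.994$&$0.988$&$0.159$&$0.8035$
\end{tabular}
\end{center}
In both rows the assumptions of Lemmas~\ref{lemma:t1} and~\ref{lemma:t2} hold, and the last entry is below $0.805$. By Lemmas~\ref{lemma:partition} and~\ref{lemma:success}, one of the runs of \Search{} finds a solution before its cutoff with probability at least~$1/4$. Section~\ref{sec:amplification} raises this probability to~$2/3$.
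\end{proof}

\subsection{Algorithm for Sampling Collisions}\label{sec:sampler}

\samplertheorem*

We call the elements of $[N]$ \emph{nodes}, and $a(x)$ the \emph{value} of the node~$x$. If $N<2n^6\sqrt F$, the procedure picks two independent uniform nodes and returns them if they form a collision. Each collision is then returned with probability $1/N^2$, which lies between $1/(4n^{12}F)$ and $1/F$. From now on, assume that $N\ge2n^6\sqrt F$. Let $\ell$ be the largest integer with
\begin{equation}\label{eq:ell}
2^\ell\sqrt F/N\le n^{-6},
\end{equation}
so that $1\le\ell\le n$. Put $\tau=n^2$ and $B=4n^3$.

\paragraph{Walks.}
For each $i\in[\ell]$, independently choose a $4\tau$-wise independent function $(g_i,r_i)$ from values to $\{0,1\}\times[N]$. A random polynomial of degree below $4\tau$ over a large enough binary field provides such a function with a polynomial-size description. The \emph{level} of a node~$x$ is the least~$i$ with $g_i(a(x))=1$, or $\ell+1$ if there is none. A node of level $i\le\ell$ has the \emph{successor} $r_i(a(x))$. Both the level and the successor depend only on the value.

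For $0\le i\le\ell$, an \emph{$i$-walk} follows successors from its start and ends at the first node of level greater than~$i$; it may be infinite. It depends only on its start and on the first~$i$ hash functions. A $0$-walk is a single node. For $i\ge1$, an $i$-walk is a concatenation of $(i-1)$-walks, which we call its \emph{pieces} and number from zero. If a piece ends at~$x$ and $g_i(a(x))=1$, the next piece starts at $r_i(a(x))$. If $g_i(a(x))=0$, the walk ends.

Every visit of an $i$-walk has an \emph{address} in $\mathbb Z_{\ge0}^i$: the number of its piece, followed by its address within that piece. Each step of the walk increases one entry of the address by one and resets the later entries to zero.

\paragraph{The procedure.}
Start two $\ell$-walks at independent uniform nodes. Give up unless both have at most $4B2^\ell$ visits and end with the same value. Otherwise, replay them aligned at their ends, and find the earliest step at which their nodes $u$ and~$v$ have equal values. Return $(u,v)$ if $u\ne v$ and both addresses have all entries at most~$\tau$. This takes time $O^*(2^\ell)=O^*(N/\sqrt F)$ and polynomial space.

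\paragraph{Positions.}
For the analysis, consider $m\le\tau+2$ numbered $i$-walks with independent uniform starts and common hash functions. A \emph{position} consists of the number of a walk and an address. It is \emph{reached} if that walk has a visit with that address. It is \emph{short} if all entries of the address are below~$\tau$. For a position~$\kappa$, let $\|\kappa\|$ be the sum of the entries of its address.

A set~$K$ of positions is \emph{fresh} if all of them are reached and the visits that strictly precede some position of~$K$ in the same walk have pairwise distinct values.

The positions form a forest. Its roots have the zero address, and the parent of any other position is obtained by decreasing the last nonzero entry by one. Let $\sz(K)$ be the number of non-root positions that belong to~$K$ or are ancestors of elements of~$K$.

Let $i\ge1$. In each walk that contains a position of~$K$, call a piece \emph{relevant} if its number is at most the largest piece number of such a position, and \emph{inner} if its number is strictly smaller. Let $J$ be the total number of inner pieces.

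\begin{lemma}\label{lemma:pieces}
Suppose that $J\le4\tau$. Let $E$ be an event that implies that $K$ is fresh and that depends only on the visits up to the positions of~$K$. Consider the experiment in which every relevant piece is an $(i-1)$-walk from its own independent uniform start. Let $E^*$ be the event that the inner pieces are finite and the concatenated pieces satisfy~$E$. Then $\Pr[E]=2^{-J}\Pr[E^*]$.
\end{lemma}

\begin{proof}
Fix the first $i-1$ hash functions, so that every piece is determined by its start. Let $h$ be the number of relevant pieces, and fix $h$ starts for which $E^*$ holds. In the experiment, they have probability $N^{-h}$.

The real walks have these pieces exactly when two conditions hold. First, the $h-J$ walks begin at the given nodes. Second, for the last node~$x$ of each inner piece, $g_i(a(x))=1$ and $r_i(a(x))$ is the start of the next piece. By freshness, these $J$ values are distinct. So the probability is $N^{-(h-J)}(2N)^{-J}=2^{-J}N^{-h}$. Summing over the starts and averaging over the hash functions proves the lemma.
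\end{proof}

\begin{lemma}\label{lemma:upper}
Let $K$ consist of at most four positions with entries at most~$\tau$, and let a node $u_\kappa$ be given for each $\kappa\in K$. The probability that $K$ is fresh and each $\kappa$ holds $u_\kappa$ is at most $2^{-\sz(K)}N^{-|K|}$.
\end{lemma}

\begin{proof}
We use induction on~$i$. For $i=0$, the positions are starts of different walks, and the probability is $N^{-|K|}$. For $i\ge1$, we have $J\le4\tau$, so Lemma~\ref{lemma:pieces} applies. Regard each piece that contains a position of~$K$ as a separate $(i-1)$-walk. This turns $K$ into a set~$K'$ of the same cardinality, with $\sz(K)=J+\sz(K')$. The event $E^*$ implies that $K'$ is fresh and holds the given nodes.
\end{proof}

\begin{lemma}\label{lemma:count}
Let $K$ consist of at most three positions with entries at most~$\tau$. Then
\[
\sum_{\lambda}2^{\sz(K)-\sz(K\cup\{\lambda\})}\le B2^i,
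\]
where $\lambda$ ranges over all positions. If the entries in~$K$ are at most $\tau/2$, then the positions~$\lambda$ that are not short contribute at most $B4^i(2/3)^{\tau/2}$.
\end{lemma}

\begin{proof}
On the path from the root to~$\lambda$, let $\mu$ be the last position that is a root or is counted in $\sz(K)$. There are at most $\sz(K)+m\le3n\tau+\tau+2\le B$ possibilities for~$\mu$. The difference of the addresses of $\lambda$ and~$\mu$ is a vector $d\in\mathbb Z_{\ge0}^i$, and adding $\lambda$ to~$K$ increases $\sz$ by~$\|d\|$. The first claim follows from $\sum_d2^{-\|d\|}=2^i$.

In the second case, $\|d\|\ge\tau/2$. Hence $2^{-\|d\|}\le(2/3)^{\tau/2}(3/4)^{\|d\|}$, and $\sum_d(3/4)^{\|d\|}=4^i$.
\end{proof}

For the lower bound, assume that $\col(a)\le F$. Fix a collision $(u,v)$ and two addresses in $\{0,\dots,\tau/2\}^\ell$. When we consider $i$-walks, $\kappa_1$ and~$\kappa_2$ denote the positions in walks $1$ and~$2$ given by the last $i$ entries of these addresses. Put $p_i=2^{-\|\kappa_1\|-\|\kappa_2\|}N^{-2}$. Let $G_i$ be the following event: $\kappa_1$ holds~$u$, $\kappa_2$ holds~$v$, and the visits preceding them are short and have pairwise distinct values, all different from $a(u)$.

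Form a list of visits. It begins with the visits of walk~$2$ that strictly precede~$\kappa_2$. It continues with all visits of walk~$1$, and then with all visits of walks $3,\dots,m$. Call the list \emph{clean} if all its visits are short and have pairwise distinct values. A clean list is finite.

\begin{lemma}\label{lemma:clean}
The probability that $G_i$ holds and the list is not clean is at most $p_i/n^2$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the first position in the list that is not short or that repeats the value of an earlier position~$\lambda'$ in the list. Under~$G_i$, it comes after~$\kappa_1$. Its entries are at most~$\tau$, since it either starts a walk or follows a short visit.

Every visit that precedes $\kappa_1$, $\kappa_2$, $\lambda$, or~$\lambda'$ in its own walk is listed before~$\lambda$. So these positions form a fresh set. We apply Lemmas~\ref{lemma:upper} and~\ref{lemma:count} in three cases.
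\begin{enumerate}
\item The position~$\lambda$ is not short. Summing over $\lambda$ and over the $N$ nodes that it may hold, we get probability at most $p_i\cdot B4^i(2/3)^{\tau/2}$.
\item We have $\lambda'=\kappa_1$. At most $\sqrt F$ nodes have the value $a(u)$, so the probability is at most $p_i\cdot B2^i\sqrt F/N$.
\item We have $\lambda'\ne\kappa_1$. The four positions are distinct, because $\kappa_2$ is not in the list. There are at most $F$ choices for the nodes at $\lambda'$ and~$\lambda$, so the probability is at most $p_i\cdot(B2^i)^2F/N^2$.
\end{enumerate}
By~\eqref{eq:ell}, the total is at most $p_i\bigl(4n^3\,4^n(2/3)^{n^2/2}+4n^{-3}+16n^{-6}\bigr)$. This is at most $p_i/n^2$ for large~$n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
\emph{Upper bound.} Suppose that the procedure returns $(u,v)$. Both walks are finite, so neither repeats a value, as a repetition would make it periodic. If the two walks share a value, their values agree from then on, so this value is at the same distance from both ends. It follows that the positions of $u$ and~$v$ form a fresh set. Summing the bound of Lemma~\ref{lemma:upper} over the two addresses, we get probability at most $4^\ell/N^2\le1/F$.

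\emph{Lower bound.} Clearly $\Pr[G_0]=p_0$. For $i\ge1$, apply Lemma~\ref{lemma:pieces} to $K=\{\kappa_1,\kappa_2\}$ and $E=G_i$. Here $J\le\tau$ and $p_i=2^{-J}p_{i-1}$. In the experiment of that lemma, regard the two pieces containing $\kappa_1$ and~$\kappa_2$ as walks $1$ and~$2$, and the inner pieces as walks $3,\dots,J+2$. If $G_{i-1}$ holds and the list is clean, then $E^*$ holds. By Lemma~\ref{lemma:clean},
\[
\frac{\Pr[G_i]}{p_i}\ge\frac{\Pr[G_{i-1}]}{p_{i-1}}-\frac1{n^2}.
\]
Hence $\Pr[G_\ell]\ge(1-1/n)p_\ell$. Let $H$ be the event that $G_\ell$ holds and the list for $m=2$ is clean. One more application of Lemma~\ref{lemma:clean} gives $\Pr[H]\ge(1-2/n)p_\ell$.

Under~$H$, the set $\{\kappa_1,\kappa_2,\lambda\}$ is fresh for every position~$\lambda$ in the list. By Lemmas~\ref{lemma:upper} and~\ref{lemma:count}, the length of the list, multiplied by the indicator of~$H$, has expectation at most $B2^\ell p_\ell$. By Markov's inequality, with probability at least $(1-2/n-1/4)p_\ell\ge p_\ell/2$ the event~$H$ holds and the list has at most $4B2^\ell$ visits.

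In that case walk~$2$ continues after~$v$ exactly as walk~$1$ does after~$u$. So neither walk is longer than the list, both end with the same value, and their values first agree at $\kappa_1$ and~$\kappa_2$. The procedure returns $(u,v)$.

These events are disjoint for different pairs of addresses. Summing over the pairs, we find that $(u,v)$ is returned with probability at least
\[
\frac{(2-2^{-\tau/2})^{2\ell}}{2N^2}\ge\frac{4^\ell}{3N^2}\ge\frac1{12\,n^{12}F}.\qedhere
\]
\end{proof}

\end{document}
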